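# Every Analytic Set Is the Sum Range of a Series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which subsets of an infinite-dimensional Banach space occur as the set of sums of the convergent rearrangements of a series: they are exactly the analytic sets. We also prove this for every non-nuclear Fréchet space. Since the Lévy–Steinitz theorem holds in nuclear Fréchet spaces, that hypothesis is sharp.

&nbsp;

The *sum range* of a series $\sum x_n$ in a real Banach space $X$ is the set
$$
\Big\{x\in X:\ x=\sum_{n=1}^\infty x_{\pi(n)}\ \text{ for some permutation }\pi\text{ of }\mathbb N\Big\}.
$$
By Riemann's theorem, a nonempty sum range in $\mathbb R$ is a point or the whole line. By the theorem of Lévy and Steinitz, the nonempty sum ranges in a finite-dimensional space are its affine subspaces [see KK].

In Problem 106 of the Scottish Book, Banach asked whether sum ranges are also affine in infinite dimensions. A counterexample in $L_2[0,1]$ is attributed to Marcinkiewicz, and V. Kadets [K] obtained one in every infinite-dimensional Banach space. M. I. Ostrovskii found a sum range that is not closed. M. I. Kadets proposed a series with exactly two sums, which P. A. Kornilov and K. Woźniakowski verified independently [KW; cf. KK].

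Answering a question of M. I. Kadets, J. O. Wojtaszczyk [W] proved that every *finite* subset of an infinite-dimensional Banach space is a sum range. He noted that the general problem, of deciding which sets are sum ranges, remained open. To our knowledge, his theorem is still the best result on realizing an arbitrarily prescribed set.

Our first theorem solves the general problem, with the same answer in every infinite-dimensional Banach space. Our second theorem concerns Fréchet spaces. There W. Banaszczyk showed that the Lévy–Steinitz theorem holds in the nuclear spaces [B1] and fails in all others [B2]. We show that wherever it fails, every analytic set is a sum range.

The method comes from the construction by Dilworth and Girardi [DG] of a nowhere weakly differentiable Pettis integral. They use Dvoretzky's theorem and Mazur's argument to obtain a decomposition into Euclidean blocks. The dyadic intervals of a sparse sequence of generations index orthogonal vectors in successive blocks, and the resulting vector measure is bounded from below by projecting onto one block. We build a finitely additive vector measure in this way, and our series lists its values on dyadic cubes.

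Two further debts should be recorded. Dvoretzky's theorem was already applied to sum ranges in [K]. Filling a square either by rows or by columns is the mechanism of the two-point example, and inequality (5) below is a relative of the lemmas in [W] on integer-valued functions of independent variables.

Recall that a subset of a complete metric space is *analytic* if it is empty or a continuous image of $\mathbb N^{\mathbb N}$. Borel subsets of Polish spaces are analytic, as are their images under Borel maps into Polish spaces [Ke, §14].

**Theorem 1.** *Let $X$ be an infinite-dimensional Banach space. A set $A\subset X$ is the sum range of a series if and only if it is analytic. In that case the series can be chosen so that every weakly convergent rearrangement also has its sum in $A$.*

*Remark.* Thus every countable set, every compact set, and every separable Borel set is a sum range. So are some non-Borel subsets of a line segment. The necessity of the condition is routine, and no novelty is claimed for it.

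*Proof.* For a given series, the permutations satisfying the Cauchy condition form a Borel subset of $\mathbb N^{\mathbb N}$. The sum is a Borel map from this set into the closed span of the terms. Hence the sum range is analytic.

Conversely, let $A$ be analytic. A series with constant nonzero terms handles $A=\emptyset$. Adjoining one term translates all sums, so we may assume that $0\in A$. Passing to an infinite-dimensional closed subspace containing $A$, we may also assume that $X$ is separable.

With Theorem 2 in view, we use only the following information. The space $X$ is a separable Fréchet space whose topology is given by seminorms $q\le p_1\le p_2\le\cdots$ with this property:

> $(\dagger)$ For each $k$ and each closed subspace $Y$ of finite codimension, there are arbitrarily large $d$ such that, for every set $D\subset\ell_2^d$ with at most $d^3$ elements, some linear map $J:\ell_2^d\to Y$ satisfies
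> $$q(Jh)\ge |h|\quad(h\in\ell_2^d),\qquad p_k(Jh)\le d^{1/10}|h|\quad(h\in D).$$

In a Banach space, take all the seminorms equal to the norm. Dvoretzky's theorem [D] gives, for every $d$, a map $J:\ell_2^d\to Y$ with $|h|\le\|Jh\|\le2|h|$. So $(\dagger)$ holds.

The plan is to code $A$ by chains of cells. The Euclidean blocks will impose a large penalty on any rearrangement that fails to follow one chain.

Give $Z=\mathbb N^{\mathbb N}$ a complete metric bounded by $1$ and a countable base $O_1,O_2,\dots$. Fix a continuous surjection $\phi:Z\to A$, and functionals $g_1,g_2,\ldots\in X^*$ that separate points. Put
$$Z_n=\{\zeta:q(\phi(\zeta))\le n\}\qquad(n\ge1).$$

The construction proceeds by levels $n=1,2,\dots$. Level $n$ ends with the choice of a finite set $\Phi_n\supset\Phi_{n-1}$ of linear functionals dominated by $q$. We write $q_n=\max_{f\in\Phi_n}|f|$. Start with $\Phi_0=\{0\}$, $Z_0=T_0=\emptyset$, and $\delta_0=1/10$.

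At level $n$, first choose a finite partition $T_n$ of $Z_n$ into nonempty sets, called *cells*, such that:

(i) each cell lies in a cell of $T_{n-1}$, called its *parent*, or is disjoint from $Z_{n-1}$;

(ii) for $j\le n$, each cell lies in $O_j$ or is disjoint from it;

(iii) on each cell, the functions $f\circ\phi$ for $f\in\Phi_{n-1}$, and the truncations to $[-n,n]$ of $g_1\circ\phi,\dots,g_n\circ\phi$, oscillate by at most $2^{-n}$.

This is possible because (iii) involves finitely many functions, all bounded on $Z_n$. Cells of different levels are regarded as distinct. Pick $a_s\in\phi(s)$ for each $s\in T_n$, so that $q(a_s)\le n$.

The *rank* of $s\in T_n$ is the largest integer $k\le n$ with $\operatorname{diam}s\le1/k$. Call $s$ *idle* if it has a parent of the same rank. Along a chain $t_k\supset t_{k+1}\supset\cdots$ with $t_n\in T_n$, the rank does not decrease. Hence $\operatorname{diam}t_n\to0$ if and only if infinitely many $t_n$ are not idle.

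Next introduce the *boards* of level $n$. These are the following disjoint copies of unit cubes:

- two copies $U_n,V_n$ of $[0,1)$;
- an ordered pair of copies of $[0,1)^2$ for each $s\in T_n$;
- an ordered pair of copies of $[0,1)^4$ for each $(s,t,\sigma)\in T_n\times T_n\times\{-1,1\}$.

A *configuration* is a measurable subset $S$ of the union of all boards, of all levels, that meets only finitely many of them. Let $u_n$ and $v_n$ be the indicator functions of $S$ on $U_n$ and $V_n$. For an ordered pair of boards, subtract the indicator of $S$ on the second from its indicator on the first. This defines functions $z_s$ on $[0,1)^2$ and $w_{s,t,\sigma}$ on $[0,1)^4$. For $s,t\in T_n$, put
$$
y_{s,t}=z_t\quad(t\ne s),\qquad\qquad y_{s,s}=\sum_{r\in T_{n+1},\ r\not\subset s}z_r .
$$
A bar over one of these functions denotes its integral, and $\|\cdot\|_1$ denotes its $L_1$ norm.

The boards of level $n$ will be divided into *grid cubes* of side $1/N_n$, where $N_n$ is a power of $2$ chosen below. Let $P_n$ denote averaging over such cubes. The *tests* of level $n$ are obtained by applying $P_n$ to the following functions of $\omega\in[0,1)^4$:
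$$
\begin{aligned}
&\text{(a)}\quad \sum_{s\in T_n}z_s(\omega_1,\omega_2)-u_n(\omega_1)+v_n(\omega_2);\\
&\text{(b)}\quad v_n(\omega_1)-u_{n+1}(\omega_1);\\
&\text{(c)}\quad z_s(\omega_1,\omega_2)+\sigma\,y_{s,t}(\omega_3,\omega_4)-w_{s,t,\sigma}(\omega)\qquad(s,t\in T_n,\ \sigma=\pm1);\\
&\text{(d)}\quad \text{the constant }\bar z_s\qquad(s\in T_n\text{ idle}).
\end{aligned}
$$
Let $b_n$ and $c_n$ be the numbers of boards and of tests of level $n$. Neither depends on $N_n$ or on later levels.

The list of tests is a vector $R_n(S)$ in the space $H_n$, the orthogonal sum of $c_n$ copies of the space of grid step functions in $L_2([0,1)^4)$. Thus $\dim H_n=c_nN_n^4$, and $|R_n(S)|$ dominates the $L_1$ norm of each test.

For linear maps $J_n:H_n\to X$ chosen below, define
$$
M_n(S)=\sum_{s\in T_n}\bar z_s\,a_s,\qquad\qquad \nu(S)=\sum_{n=1}^\infty\big(M_n(S)+J_nR_n(S)\big).
$$
The last sum is finite, and $\nu$ is finitely additive. **The terms of our series are the vectors $\nu(Q)$, where $Q$ runs through the grid cubes of all the boards.** Observe that
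$$
M_n(S)=0\ \text{ and }\ R_n(S)=0\quad\text{if $S$ contains all boards of levels $n$ and $n+1$.}\tag{1}
$$

To finish level $n$, we must choose $N_n$, $J_n$, and $\Phi_n$. Take $0<\delta_n\le\delta_{n-1}$ with
$$\delta_n\Big(n+1+\max_{s\in T_n}p_n(a_s)\Big)\le2^{-n},$$
and put
$$
\eta_n=\frac{\delta_n^2}{6|T_n|^2},\qquad K_n=n+8+\sum_{m\le n}m|T_m|,\qquad W_n=\frac{4(n+K_n)}{\eta_n}.
$$
Let $Y_n$ be the common kernel of $g_1,\dots,g_n$ and the members of $\Phi_{n-1}$.

A *sliver* is a box in a board, one side of which lies within a single grid interval, while its other sides have grid endpoints. We claim that we can arrange $N_n\ge1/\delta_n$ together with
$$
J_nH_n\subset Y_n,\qquad q(J_nh)\ge W_n|h|\quad(h\in H_n),\tag{2}
$$
$$
p_n(\nu(B))\le 2^{-n}/b_n\quad\text{for every sliver $B$ of level $n$.}\tag{3}
$$

Indeed, for such a sliver,
$$\nu(B)=M_n(B)+J_{n-1}R_{n-1}(B)+J_nR_n(B),$$
with the middle term absent if $n=1$. No later choice affects this expression. Since $B$ has measure at most $1/N_n$, while $N_{n-1}$ and $J_{n-1}$ are already fixed, the first two terms tend to $0$ uniformly in $B$ as $N_n\to\infty$.

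For the third term, widen the short side of $B$ to its full grid interval, obtaining a box $B'$. Then $R_n(B)=\lambda R_n(B')$ with $0\le\lambda\le1$. The vectors $R_n(B')$ form a set $D$ with at most $b_nN_n^8$ elements. Each has norm at most $(c_n/N_n)^{1/2}$, because a board enters a given test at most once.

Take a large $d$ from $(\dagger)$, applied to $p_n$ and $Y_n$. Let $N_n$ be the largest power of $2$ with $c_nN_n^4\le d$, and regard $H_n$ as a subspace of $\ell_2^d$. If $d\ge b_n$, then $|D|\le d^3$, so $(\dagger)$ supplies a map $J$. Put $J_n=W_nJ|_{H_n}$. Then (2) holds, and
$$
p_n(J_nR_n(B))\le W_n\,(16c_nN_n^4)^{1/10}\,(c_n/N_n)^{1/2}.
$$
The right side tends to $0$ as $d\to\infty$, which proves the claim.

Finally, use compactness and the Hahn–Banach theorem to choose $\Phi_n$ so that $q\le2q_n$ on $J_1H_1+\dots+J_nH_n$. This completes level $n$.

Suppose that $x_m\in J_mH_m$, with only finitely many nonzero. Since $\Phi_n$ annihilates $x_m$ for $m>n$, we have $q(x_1+\dots+x_n)\le2q_n(\sum_mx_m)$. Using this for $n$ and for $n-1$ gives
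$$
q(x_n)\le4\,q_n\Big(\sum_mx_m\Big).\tag{4}
$$

*We first show that each point of $A$ is a sum.* Let $a=\phi(\zeta)$, and choose $k$ with $\zeta\in Z_k$. For $n\ge k$, let $t_n\in T_n$ be the cell containing $\zeta$. By (i) and (ii), these cells decrease and their diameters tend to $0$. Hence $a_{t_n}\to a$.

Put $\ell_k=0$. Let $\ell_{n+1}=\ell_n$ if $t_n$ is idle, and $\ell_{n+1}=\ell_n+1$ otherwise. Then $\ell_n\to\infty$.

We give each board a label $(\ell,j)$, and let $S(\tau)$ consist, on that board, of the points with $\ell+\omega_j<\tau$. Boards of levels below $k$ get the label $(-1,1)$. For $n\ge k$:

- $U_n$ gets $(\ell_n,1)$, and $V_n$ gets $(\ell_{n+1},1)$;
- the two boards of $t_n$ get $(\ell_n,1)$ and $(\ell_{n+1},2)$, in that order;
- both boards of any other $s\in T_n$ get $(\ell_n,1)$.

For $S(\tau)$ we then have $v_n=u_{n+1}$ and $z_{t_n}(\omega_1,\omega_2)=u_n(\omega_1)-v_n(\omega_2)$, while $z_s=0$ for $s\neq t_n$. Consequently
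$$
z_s(\omega_1,\omega_2)+\sigma y_{s,t}(\omega_3,\omega_4)=
\begin{cases}
z_{t_n}(\omega_1,\omega_2)& \text{if } s=t_n,\\
\sigma z_{t_n}(\omega_3,\omega_4)& \text{if } s\ne t_n=t,\\
\sigma z_{t_{n+1}}(\omega_3,\omega_4)& \text{if } s=t\ne t_n,\\
0&\text{otherwise.}
\end{cases}
$$
In each case this has the form $1_{\{\ell+\omega_j<\tau\}}-1_{\{\ell'+\omega_{j'}<\tau\}}$, where $\ell,\ell'\in\{\ell_n,\ell_{n+1},\ell_{n+2}\}$ and $j,j'$ do not depend on $\tau$. Give the boards of $(s,t,\sigma)$ the labels $(\ell,j)$ and $(\ell',j')$.

Since $\ell_n\to\infty$, each $S(\tau)$ is a configuration. All its tests of levels $n\ge k$ vanish. For (d), this uses $\ell_{n+1}=\ell_n$ when $t_n$ is idle. By (1), for large $\tau$,
$$
\nu(S(\tau))=\sum_{n\ge k}(\bar u_n-\bar u_{n+1})\,a_{t_n}.
$$
This is a convex combination, and each fixed coefficient is eventually $0$. Thus $\nu(S(\tau))\to a$ as $\tau\to\infty$.

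Define the *date* of a grid cube, in a board labelled $(\ell,j)$, to be $\ell$ plus the left endpoint of its $j$-th side. Only finitely many cubes have date below a given bound. Enumerate the cubes by date, breaking ties board by board, and lexicographically within a board.

Let $S$ be the union of an initial segment whose last cube has date $\tau$. Then $S\supset S(\tau)$. On each board, $S\setminus S(\tau)$ is empty, or a single sliver, or a lexicographic initial segment of one layer of cubes. In every case it is a union of at most three disjoint slivers.

For fixed $m$ and large $\tau$, this difference misses all levels up to $m$. So (3) gives
$$p_m\big(\nu(S)-\nu(S(\tau))\big)\le3\cdot2^{-m}.$$
Hence this rearrangement converges to $a$.

*We now show that no other sums occur.* Fix any enumeration of the grid cubes, and let $S_i$ be the union of the first $i$ of them, with $S_0=\emptyset$. We refer to $i$ as time and, when necessary, display it as a superscript. Assume only that
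$$C=\sup_iq(\nu(S_i))<\infty,$$
as is the case for a weakly convergent rearrangement. Since the $g_j$ separate points, it suffices to find $a\in A$ with
$$
\lim_{i\to\infty} g_j(\nu(S_i))=g_j(a)\qquad\text{for every }j.\tag{$\ddagger$}
$$

For $I\le\infty$, call level $n$ *sound up to $I$* if each of its tests has $L_1$ norm at most $\eta_n$ at all times $i\le I$. Note that $P_n$ fixes the functions that $S_i$ defines on the boards of level $n$. If level $n$ is sound up to $I$, we claim that
$$
\|z_s^i\|_1\,\|P_ny_{s,t}^j\|_1\le6\eta_n\qquad(s,t\in T_n;\ \ i,j\le I).\tag{5}
$$

To prove this, fix $\omega$. Write $z^i=z_s^i(\omega_1,\omega_2)$ and $y^i=(P_ny^i_{s,t})(\omega_3,\omega_4)$. Let $\rho^i$ be the sum of the moduli at $\omega$ of the two tests (c) belonging to $(s,t)$.

Because the sets $S_i$ increase, each $w=w_{s,t,\sigma}(\omega)$ satisfies $|w^i-w^j|\le1$ as well as $|w^i|\le1$. Choosing $\sigma$ suitably in each case, we obtain
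$$
|z^i|+|y^i|\le1+\rho^i,\qquad\quad |z^i-z^j|+|y^i-y^j|\le1+\rho^i+\rho^j .
$$
Suppose that $z^i\ne0$. Then $|z^i|=1$, so $|y^i|\le\rho^i$. If $z^j\ne0$, then likewise $|y^j|\le\rho^j$. If $z^j=0$, the second inequality gives $|y^j|\le2\rho^i+\rho^j$. Thus
$$|z^i||y^j|\le2\rho^i+\rho^j$$
in all cases. The two factors depend on different variables, so integration gives (5).

Still assuming level $n$ sound up to $I$, choose $t_n\in T_n$ to maximize $\alpha_s=\sup_{i\le I}\|z_s^i\|_1$. For $s\ne t_n$, inequality (5) gives $\alpha_s^2\le\alpha_s\alpha_{t_n}\le\delta_n^2/|T_n|^2$. Using also tests (a) and (b), we get, at all times up to $I$,
$$
\sum_{s\ne t_n}\|z_s\|_1\le\delta_n,\qquad\quad|\bar z_{t_n}-\bar u_n+\bar u_{n+1}|\le2\delta_n.\tag{6}
$$

If level $n+1$ is also sound up to $I$, then
$$
\text{either}\quad t_{n+1}\subset t_n,\quad\text{or}\quad\bar u_{n+1}\le5\delta_n\ \text{ at all times up to }I.\tag{7}
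$$
Indeed, suppose that $t_{n+1}\not\subset t_n$, and consider a time at which $\bar v_n\le\frac12$. Then $\|v_n-c\|_1\ge\bar v_n$ for every constant $c$. So (a) and (6) give
$$\|z_{t_n}\|_1\ge\bar v_n-2\delta_n.$$

The sum defining $y_{t_n,t_n}$ includes $z_{t_{n+1}}$. By (a) and (6) at level $n+1$, it is within $\delta_{n+1}+\eta_{n+1}$ of $u_{n+1}(\omega_1)-v_{n+1}(\omega_2)$ in $L_1$. By (b), the function $P_ny_{t_n,t_n}$ is therefore within $3\delta_n$ of $v_n(\omega_1)-(P_nv_{n+1})(\omega_2)$. Hence
$$\|P_ny_{t_n,t_n}\|_1\ge\bar v_n-3\delta_n .$$

Since $6\eta_n\le\delta_n^2$, inequality (5) forces $\bar v_n\le4\delta_n$. Now $\bar v_n$ starts at $0$ and grows in steps of at most $1/N_n\le\delta_n$, and $5\delta_n\le\frac12$. By induction on time, $\bar v_n\le4\delta_n$ up to $I$. Test (b) then gives (7).

Suppose next that all levels $m\ge k$ are sound up to $I$. Put $e_m=M_m-(\bar u_m-\bar u_{m+1})a_{t_m}$. By (6) and the choice of $\delta_m$, we have $p_m(e_m)\le3\cdot2^{-m}$ at all times up to $I$. Summation by parts gives
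$$
\sum_{m\ge k}M_m=\bar u_k\,a_{t_k}+\sum_{m\ge k}\bar u_{m+1}\,(a_{t_{m+1}}-a_{t_m})+\sum_{m\ge k}e_m,\tag{8}
$$
where, at any given time, all the sums are finite.

We can now show that every level $n\ge C$ is sound at all times. Fix a finite $I$. All sufficiently high levels are sound up to $I$, since their tests vanish. Arguing downward, let $n\ge C$ and assume that all levels above $n$ are sound up to $I$.

Let $m>n$. If $t_{m+1}\subset t_m$, then $q_n(a_{t_{m+1}}-a_{t_m})\le2^{-m}$ by (iii). Otherwise (7) gives
$$\bar u_{m+1}\,q_n(a_{t_{m+1}}-a_{t_m})\le5\delta_m(2m+1)\le10\cdot2^{-m}.$$
Thus (8), with $k=n+1$, yields for $i\le I$
$$
q_n\Big(\sum_mM_m(S_i)\Big)\le\sum_{m\le n}m|T_m|+(n+1)+13\sum_{m>n}2^{-m}\le K_n .
$$
By (2) and (4),
$$
W_n|R_n(S_i)|\le4\,q_n\Big(\nu(S_i)-\sum_mM_m(S_i)\Big)\le4(n+K_n)=W_n\eta_n .
$$
So level $n$ is sound up to $I$, completing the induction.

As $I$ was arbitrary, we may now take $I=\infty$ and let $t_n$, for $n\ge C$, be the corresponding cells. Each $\bar u_{n+1}$ eventually equals $1$, so (7) shows that $t_{n+1}\subset t_n$.

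If $t_n$ is idle, then (d) and (6) give $|\bar u_n-\bar u_{n+1}|\le3\delta_n$ at all times. If all but finitely many $t_n$ were idle, then for large $k$ we would have $\bar u_k\le3\sum_{n\ge k}\delta_n<1$ at all times. This is impossible, so $\operatorname{diam}t_n\to0$. The closures of the $t_n$ therefore shrink to a point $\zeta\in Z$, and
$$a_{t_n}\to a:=\phi(\zeta)\in A .$$

Fix $j$. There is $L$ with $|g_j|\le Lp_m$ for all large $m$. The sequence $(g_j(a_{t_m}))$ is bounded, so (iii) gives $|g_j(a_{t_{m+1}}-a_{t_m})|\le2^{-m}$ for all large $m$.

Take a large $k\ge j$, and let $i$ be so large that $S_i$ contains every board of level at most $k$. Then $\bar u_k=1$, and by (1) the summands of $\nu(S_i)$ with index below $k$ vanish. Also $g_j$ annihilates $J_mH_m$ for $m\ge k$. Hence (8) gives
$$
|g_j(\nu(S_i))-g_j(a_{t_k})|\le(1+3L)\,2^{1-k}.
$$
Letting $i\to\infty$ and then $k\to\infty$ proves $(\ddagger)$. ∎

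&nbsp;

Condition $(\dagger)$ asks much less than Dvoretzky's theorem provides. The upper estimate is needed only on a prescribed set of polynomial size, and it may lose a small power of the dimension. The next theorem uses this slack to reach every Fréchet space not covered by [B1].

**Theorem 2.** *Theorem 1 holds for every non-nuclear Fréchet space $X$.*

The use of volume ratios to detect non-nuclearity in this subject goes back to Banaszczyk [B2].

*Proof.* The necessity is proved as before. For the sufficiency, recall Grothendieck's theorem that a Fréchet space is nuclear exactly when all its unconditionally convergent series converge absolutely [Pie, §4.2]. It follows that an analytic set $A\subset X$ lies in a separable closed subspace that is not nuclear. So we may assume that $X$ is separable, and it remains to verify $(\dagger)$.

Let $q\le p$ be continuous seminorms with unit balls $B_q$ and $B_p$, and let $Y$ be a closed subspace of finite codimension. Put
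$$
\gamma_n(p,q,Y)=\sup_F\Big(\frac{\operatorname{vol}(F\cap B_p)}{\operatorname{vol}(F\cap B_q)}\Big)^{1/n},
$$
where $F$ runs over the $n$-dimensional subspaces of $Y$ on which $q$ is a norm, and $\sup\emptyset=0$.

Let $\kappa_n(p,q,Y)$ be the infimum of those $\lambda>0$ for which all of $Y\cap B_p$ lies within $q$-distance $\lambda$ of some subspace of $X$ of dimension less than $n$. By Mityagin's criterion [Pie, §9.4], $X$ is nuclear if for each $q$ there is $p\ge q$ with $\kappa_n(p,q,X)=O(n^{-4})$.

First we note that $\kappa_n\le n\gamma_n$. If $0<\lambda<\kappa_n$, choose $x_1,\dots,x_n\in Y\cap B_p$, each at $q$-distance more than $\lambda$ from the span of its predecessors. Then $q$ is a norm on their span $F$. There are functionals $f_k$ dominated by $q$ with $f_k(x_k)>\lambda$ and $f_k(x_j)=0$ for $j<k$. In the coordinates given by the $x_k$,
$$\operatorname{vol}(F\cap B_q)\le(2/\lambda)^n,\qquad \operatorname{vol}(F\cap B_p)\ge2^n/n!.$$
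Hence $\gamma_n\ge\lambda/n$.

Put $\epsilon=1/100$. We claim that there is a continuous seminorm $q$ such that
$$
\text{for all $p\ge q$ and all $Y$,}\qquad\gamma_n(p,q,Y)>n^{-\epsilon}\ \text{ for infinitely many }n.\tag{$\lozenge$}
$$
Suppose not. Starting from any $q$, apply the negation $500$ times in succession and intersect the resulting subspaces. Volume ratios on a fixed $F$ multiply, so we obtain $p$ and $Y$ with $\gamma_n(p,q,Y)\le n^{-5}$ for large $n$.

Let $\pi$ be a continuous projection onto $Y$, let $c=\dim\ker\pi$, and put $p'=\max(p,p\circ\pi)$. Then $B_{p'}\subset(Y\cap B_p)+\ker\pi$, and so
$$\kappa_{n+c}(p',q,X)\le\kappa_n(p,q,Y)\le n^{-4}$$
for large $n$. This makes $X$ nuclear, a contradiction.

Fix $q$ satisfying $(\lozenge)$, and seminorms $q\le p_1\le p_2\le\cdots$ defining the topology. Given $p=p_k$ and $Y$, take a large $n$ and a subspace $F\subset Y$ witnessing $(\lozenge)$. Below, $C_1,C_2,C_3$ are absolute constants.

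By the theorem of Figiel, Tomczak-Jaegermann, and Pisier [Pis, Chapters 2 and 3], we may identify $F$ with $\mathbb R^n$ so that a standard Gaussian vector $G$ satisfies
$$\mathbb E\,p(G)\le1,\qquad \mathbb E\,p^*(G)\le C_1n\log n,$$
where $p^*$ is the dual norm. Urysohn's inequality [Pis, Chapter 1] gives
$$
\operatorname{vol}(F\cap B_p)^{1/n}\le\operatorname{vol}(B_2^n)^{1/n}\,\frac{\mathbb E\,p^*(G)}{\mathbb E|G|}\le C_2\log n .
$$
Thus $\operatorname{vol}(F\cap B_q)^{1/n}\le C_2n^\epsilon\log n$. The density of $G$ is at most $1$, so for large $n$,
$$
\mathbb P\big(q(G)\le2n^{-2\epsilon}\big)\le(2C_2n^{-\epsilon}\log n)^n\le e^{-n}.
$$
The equivalence of moments of norms of Gaussian vectors [Pis, Chapter 4] gives $\mathbb E\,p(G)^{200}\le C_3$. Hence
$$\mathbb P\big(p(G)>n^\epsilon\big)\le C_3n^{-2}.$$

Let $d=\lfloor\sqrt n\rfloor$, and let $D\subset\ell_2^d$ have at most $d^3$ elements. Define $\Gamma h=\sum_{i\le d}h_iG_i$, where the $G_i$ are independent copies of $G$. For each unit vector $h$, the vector $\Gamma h$ is distributed as $G$.

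Choose an $n^{-2\epsilon}/(4d)$-net $\mathcal N$ in the unit sphere of $\ell_2^d$ with at most $(12dn^{2\epsilon})^d=e^{o(n)}$ points. Outside an event of probability at most $\frac14+e^{o(n)-n}+C_3n^{-1/2}$, we have
$$
\sum_{i\le d}p(G_i)\le4d,\qquad q(\Gamma h)>2n^{-2\epsilon}\ \ (h\in\mathcal N),\qquad p(\Gamma h)\le n^{\epsilon}|h|\ \ (h\in D).
$$
For large $n$, independently of $D$, this bound on the probability is less than $1$. Fix an outcome satisfying all three conditions.

The first two conditions give $q(\Gamma h)\ge n^{-2\epsilon}|h|$ for every $h$. Since $n^{3\epsilon}\le d^{1/10}$ for large $n$, the map $J=n^{2\epsilon}\Gamma$ satisfies $(\dagger)$. ∎

&nbsp;

By [B1], every nonempty sum range in a nuclear Fréchet space is a closed affine subspace. A line contains two-point sets and non-Borel analytic sets, so Theorem 2 yields a dichotomy.

**Corollary 3.** *For a nonzero Fréchet space $X$, the following are equivalent.*

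1. *$X$ is not nuclear.*
2. *Some series in $X$ has exactly two sums.*
3. *Some series in $X$ has a sum range that is not Borel.*
4. *Every analytic subset of $X$ is a sum range.*

*Remark.* We believe that the question whether the first condition implies the second was raised by J. Bonet.

The proof of $(\ddagger)$ used only the boundedness of the partial sums. If $X$ is a Banach space with separable dual, the functionals $g_j$ may be taken dense in $X^*$. Then $(\ddagger)$ says that the partial sums converge weakly.

**Corollary 4.** *Let $X$ be an infinite-dimensional Banach space with separable dual, and let $A\subset X$ be nonempty and analytic. There is a series with sum range $A$, each rearrangement of which either has unbounded partial sums or converges weakly to a point of $A$.*

Finally, the proof shows why no geometric condition on $A$ is needed. Weak convergence alone cannot prevent a rearrangement from moving between different sums, and in finite dimensions such movement produces the affine structure. Here a sliver has Euclidean size of order $N_n^{-1/2}$, while a failure of soundness has size at least $\eta_n$, which was fixed before $N_n$. A single weight $W_n$ can therefore leave the first negligible and make the second arbitrarily large.
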